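\documentclass[11pt]{amsart}
\usepackage[letterpaper,hmargin=1.3in,vmargin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\He}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\gv}{\mathrm{gv}}

\title{$C^1$ Contact Foliations and the Godbillon-Vey Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the Godbillon-Vey class for transversely contact foliations
which are only $C^1$, or Lipschitz. As a consequence, Tsuboi's theorem on
the contractibility of the framed Haefliger space of class $C^1$ is false in
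contact geometry: in codimension $2n+1$ there is a homotopy class of
infinite order in degree $4n+3$. We also show that the group of compactly
supported $C^1$ contactomorphisms of any cooriented contact manifold has,
as a discrete group, nonzero homology in infinitely many degrees.
\end{abstract}

\maketitle

\section{Introduction}

The question behind this paper is how much of the homotopy theory of
foliations remains when the holonomy has only one derivative. Foliations of
codimension $q$ and class $C^r$ with trivialized normal bundle are classified
by Haefliger's space $B\overline\Gamma{}^r_q$, \cite{Hae}. For $r\geq2$ this
space carries secondary characteristic classes, the first of which is the
Godbillon-Vey class in degree $2q+1$. For $r=1$ nothing is left. Tsuboi proved
that $B\overline\Gamma{}^1_q$ is contractible, \cite{Ts89}. Thus a group of all
compactly supported $C^1$ diffeomorphisms has the same homology whether it is
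regarded as a discrete or as a topological group. The corresponding results
for homeomorphisms and for Lipschitz homeomorphisms go back to \cite{Ma}, \cite{Ts85}.

For foliations with a transverse contact structure, of codimension $q=2n+1$,
the known results concern the lowest degrees. McDuff showed that the framed
classifying space in the smooth category is $(2n+1)$-connected, \cite{McD}.
Tsuboi proved that the first homology of the classifying space for $C^r$
contact foliated products vanishes when $1\leq r<n+\frac32$, \cite{Ts08}.
Rybicki did the same for $r=\infty$, \cite{Ry}; see also \cite{Oh}.
Nariman established the contact Mather-Thurston theorem and deduced that the
smooth space is $(2n+2)$-connected, \cite{Na}. Everything in this list agrees
with the behaviour of general diffeomorphisms. To our knowledge it has remained
undecided whether the vanishing in class $C^1$ continues in all degrees, that is,
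whether the contractibility theorem of \cite{Ts89} holds for contact foliations.

We prove that it does not, for any $n\geq 1$. The Godbillon-Vey class extends to
transversely contact Haefliger structures of class $C^1$ and even to Lipschitz
ones (Theorem \ref{class}). It is nonzero on $\pi_{4n+3}$ of the framed
classifying space (Theorem \ref{homotopy}). It also gives a class of degree
$2n+2$, with all powers nonzero, in the cohomology of the discrete group of
compactly supported $C^1$ contactomorphisms of any cooriented contact manifold
(Theorem \ref{group}). In particular the $C^1$ space is at most
$(4n+2)$-connected. We do not determine its exact connectivity.

Two difficulties have to be dealt with. The Godbillon-Vey class is built from
expressions
\begin{equation}\label{jac}
\int f_0\,df_1\wedge\dots\wedge df_q\ ,
\end{equation}
where the $f_i$ are logarithms of Jacobians of holonomy maps. The first
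difficulty is that the Jacobian of a $C^1$ map is in general only continuous.
Here the contact condition helps, since it forces the Jacobian to have
derivatives along the contact hyperplanes. The second difficulty is that
\eqref{jac} also contains a derivative across the hyperplanes, where we
only have H\"older exponent $\frac12$. This is less than the exponent,
larger than $q/(q+1)$, required for the extension of the Godbillon-Vey class
by Hurder and Katok, \cite{HK}.

If the transverse derivative is counted twice, as it is on the Heisenberg
group, then \eqref{jac} has $2n+2$ derivatives distributed over $2n+2$ functions.
We are therefore exactly at the critical regularity, and a direct estimate
of the regularized integral diverges logarithmically. We show that there is no
divergence. The derivative of the integral with respect to the cutoff is a
determinant, and two of its columns are square integrable over the scales.
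Estimating a Jacobian by extension to a half-space is a familiar method
in Euclidean space, \cite{BN}, \cite{LS}, and the convolution estimates
that we use are standard, \cite{FS}.

Section 2 contains the regularity of the conformal factor, and Section 3 the
extension of the integral \eqref{jac}. The characteristic class is defined in
Section 4. Its consequences for the classifying space and for groups of
contactomorphisms are derived in Sections 5 and 6. The comparison with the
classical Godbillon-Vey form is carried out in the Appendix.

\section{Contact Pseudogroup}

Fix $n\geq1$ and put $q=2n+1$. The Heisenberg group $\He$ is
$\R^n\times\R^n\times\R$ with the product
\[(x,y,z)(x',y',z')=\big(x+x',\,y+y',\,z+z'+\tfrac12(x\cdot y'-y\cdot x')\big)\ .\]
Lebesgue measure is left and right invariant. The vector fields
\[X_j=\partial_{x_j}-\tfrac12y_j\partial_z\ ,\qquad
X_{n+j}=\partial_{y_j}+\tfrac12x_j\partial_z\ ,\qquad Z=\partial_z\]
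are left invariant, and $X_1,\dots,X_{2n}$ span the kernel of the contact form
\[\alpha=dz+\tfrac12\sum_j(y_j\,dx_j-x_j\,dy_j)\ .\]
We orient $\He$ by $\alpha\wedge(d\alpha)^n$ and write
$\nabla f=(X_1f,\dots,X_{2n}f)$. Unless stated otherwise, the words Lipschitz
and $C^1$ refer to the Euclidean structure of $\R^q$.

\begin{definition} A contact map is a locally bi-Lipschitz homeomorphism
$g:U\to V$ between open subsets of $\He$ such that
$g^*\alpha=\lambda_g\alpha$ almost everywhere, with $\lambda_g>0$.
The \'etale groupoid of germs of contact maps is denoted by $\Gamma^{\Lip}$.
The subgroupoids of germs of $C^1$ and of smooth contact diffeomorphisms are
denoted by $\Gamma^1$ and $\Gamma^\infty$.
\end{definition}

\begin{definition} For $U\subset\He$ open, $\A(U)$ is the space of locally bounded
measurable real functions $f$ on $U$ whose distributional gradient $\nabla f$ is
locally bounded. A sequence $f^\nu$ converges to $f$ in $\A(U)$ if, on each compact
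subset, $f^\nu\to f$ uniformly, $\nabla f^\nu$ is uniformly bounded and
$\nabla f^\nu\to\nabla f$ in $L^2$. For convergence in the subspace $\A_c(U)$
of compactly supported functions we require in addition that the supports stay in
a fixed compact subset of $U$.
\end{definition}

We shall regularize by the group convolution
$f*\psi(p)=\int f(u)\psi(u^{-1}p)\,du$. Let
\[Y_j=\partial_{x_j}+\tfrac12y_j\partial_z\ ,\qquad
Y_{n+j}=\partial_{y_j}-\tfrac12x_j\partial_z\]
be the right invariant fields corresponding to the $X_j$. Then
$X_j(f*\psi)=f*X_j\psi$, similarly for $Z$, and $(X_jf)*\psi=f*Y_j\psi$.
The dilations $\delta_t(x,y,z)=(tx,ty,t^2z)$ are automorphisms of $\He$, and we set
$\psi_t=t^{-q-1}\psi\circ\delta_{1/t}$, so that $\|\psi_t\|_1=\|\psi\|_1$.

\begin{lemma}\label{div} Let $\chi\in C_c^\infty(\He)$ have integral zero. There are
$\psi^1,\dots,\psi^{2n}\in C^\infty_c(\He)$ such that for all $t>0$ and all
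distributions $f$,
\begin{equation}\label{move}
t^{-1}f*\chi_t=\sum_{k=1}^{2n}(X_kf)*\psi^k_t\ .
\end{equation}
If $\int x_j\chi=\int y_j\chi=0$ for all $j$, then each $\psi^k$ has integral zero.
\end{lemma}

\begin{proof} The function $\chi$ is the Euclidean divergence of a compactly
supported smooth vector field. For any function $a$,
\[\partial_{x_j}a=Y_ja-Z(\tfrac12y_ja)\ ,\qquad
\partial_{y_j}a=Y_{n+j}a+Z(\tfrac12x_ja)\ ,\]
and $Z=[Y_{n+1},Y_1]$. Hence $\chi=\sum Y_k\psi^k$ with $\psi^k\in C_c^\infty(\He)$.
Formula \eqref{move} follows from $Y_k(\psi_t)=t^{-1}(Y_k\psi)_t$.
Integration by parts gives $\int x_j\chi=-\int\psi^j$ and
$\int y_j\chi=-\int\psi^{n+j}$.
\end{proof}

Fix once and for all $\varphi\in C_c^\infty(\He)$ with integral one and
$\varphi(-x,-y,z)=\varphi(x,y,z)$. The \emph{extension} of $f\in\A_c(\He)$ is the
smooth function
\[F(p,t)=f*\varphi_t(p)\ ,\qquad p\in\He,\ t>0\ .\]

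\begin{lemma}\label{ext} Each of the functions $X_jF$, $tZF$ and $\partial_tF$ has the
form $\sum_k(X_kf)*\psi^k_t$, with kernels $\psi^k\in C_c^\infty(\He)$ independent
of $f$. For $tZF$ and $\partial_tF$ the kernels have integral zero. In particular
all these functions are bounded by a constant times $\|\nabla f\|_\infty$.
\end{lemma}

\begin{proof} They are equal to $t^{-1}f*\chi_t$ with $\chi=X_j\varphi$,
$\chi=Z\varphi$ and $\chi=\partial_t\varphi_t|_{t=1}$ respectively. In each case
$\int\chi=0$. In the last two cases $\chi$ is even in $(x,y)$, so its moments
against $x_j$ and $y_j$ vanish. Now apply Lemma \ref{div}.
\end{proof}

Since $\partial_tF$ is bounded, $F(\cdot,t)$ converges uniformly as $t\to0$.
After multiplication by cutoff functions, this shows that every element of $\A(U)$
has a continuous representative, which we always use.

Convolution on the other side commutes with the left invariant fields,
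$X_j(\varphi_\epsilon*f)=\varphi_\epsilon*X_jf$. Therefore
$\varphi_\epsilon*f\to f$ in $\A_c(\He)$ as $\epsilon\to0$. It follows that an
element of $\A(U)$ is a limit of smooth functions on each relatively compact open
subset of $U$. By this approximation the Leibniz rule and the chain rule hold for
$\nabla$. Thus $\A(U)$ is an algebra with sequentially continuous multiplication,
and it contains the logarithms of its everywhere positive elements.

\begin{proposition}\label{factor} Let $g:U\to V$ be a contact map.

{\rm(i)} The Jacobian of $g$ is $\lambda_g^{n+1}$, and $\log\lambda_g\in\A(U)$.

{\rm(ii)} Composition with $g$ is a sequentially continuous map $\A(V)\to\A(U)$.
\end{proposition}

\begin{proof} Write $\lambda=\lambda_g$; this function is locally bounded.
The Euclidean mollifications of $g$ converge to $g$ locally uniformly, and their
derivatives converge almost everywhere and are locally uniformly bounded. Hence
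$d(g^*\alpha)=g^*d\alpha$ in the sense of distributions, that is,
\[d\lambda\wedge\alpha+\lambda\,d\alpha=g^*d\alpha\ .\]
The right hand side involves only first derivatives of $g$. Evaluating on the
pairs $(X_i,X_j)$ we find that $g^*d\alpha=\lambda\,d\alpha$ on $\ker\alpha$.
So $g$ multiplies $\alpha\wedge(d\alpha)^n$ by $\lambda^{n+1}$. As $g$ is
locally bi-Lipschitz, $\lambda$ is locally bounded away from zero. Evaluating on
$(X_j,Z)$ we get
\begin{equation}\label{gain}
X_j\lambda=(g^*d\alpha)(X_j,Z)\ ,
\end{equation}
which is locally bounded. This proves (i).

The derivative of $g$ preserves $\ker\alpha$ almost everywhere. For smooth $f$ we
therefore have
\[X_j(f\circ g)=\sum_ka_{jk}\,(X_kf)\circ g\ ,\]
with locally bounded coefficients $a_{jk}$ depending only on $g$. Composition
with $g$ is locally bounded on $L^2$ and on $L^\infty$. By approximation the
formula holds for all $f\in\A(V)$, and (ii) follows from it.
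\end{proof}

\section{Extension of the Jacobian integral}

We need the square function estimate on $\He$, \cite{FS}, and include its short proof.

\begin{lemma}\label{square} If $\psi\in C_c^\infty(\He)$ has integral zero, then
\[\int_0^\infty\|h*\psi_t\|_2^2\,\frac{dt}t\leq C_\psi\|h\|_2^2
\qquad\text{for all }h\in L^2(\He)\ .\]
\end{lemma}

\begin{proof} Let $T_th=h*\psi_t$. The adjoint is $T_s^*h=h*\check\psi_s$, where
$\check\psi(u)=\psi(u^{-1})$. Let $\psi^k$ be the kernels given by Lemma \ref{div}
for $\chi=\psi$. Then
\[T_tT_s^*h=\frac ts\sum_kh*(X_k\check\psi)_s*\psi^k_t\ ,\]
so $\|T_tT_s^*\|\leq Ct/s$. Taking adjoints we obtain
$\|T_tT_s^*\|\leq C\min(t/s,s/t)$. For $0<a<b$ let $T$ be the operator
$h\mapsto(T_th)_{a<t<b}$, with values in $L^2(\He\times(a,b),dp\,dt/t)$.
The operator $TT^*$ has the kernel $T_tT_s^*$. By the Schur test its norm is at
most $2C$, independently of $a$ and $b$.
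\end{proof}

\begin{theorem}\label{integral} For each open $U\subset\He$ there is a unique
multilinear form
\[I_U:\A_c(U)\times\A(U)^q\to\R\]
which is jointly sequentially continuous and is given by \eqref{jac} on locally
Lipschitz functions. Its value depends only on the restrictions of the $f_i$ to a
neighbourhood of the support of $f_0$, and does not change if $U$ is replaced by
such a neighbourhood. For every contact map $g:U\to V$,
\begin{equation}\label{inv}
I_U(f_0\circ g,\dots,f_q\circ g)=I_V(f_0,\dots,f_q)\ .
\end{equation}
\end{theorem}

\begin{proof} Suppose first that $f_0,\dots,f_q\in\A_c(\He)$, and let
$F_0,\dots,F_q$ be their extensions. On $\He\times(0,\infty)$ write
\[dF_0\wedge\dots\wedge dF_q=\Delta\ \frac{dt}t\wedge dp\ ,\]
where $dp$ is the positively oriented Lebesgue volume form. Up to a fixed sign,
$\Delta$ is the determinant of the square matrix with the rows
\[\big(\partial_tF_i,\ tZF_i,\ X_1F_i,\ \dots,\ X_{2n}F_i\big)\ ,\qquad i=0,\dots,q\ .\]
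By Lemmas \ref{ext} and \ref{square}, the first two entries of the $i$:th row lie in
$L^2(dp\,dt/t)$, with norm at most $C\|\nabla f_i\|_2$. The other entries are
bounded by $C\|\nabla f_i\|_\infty$. Each term of the determinant contains exactly
one entry from each column. Hence $\Delta$ is integrable,
\[\int_0^\infty\!\!\int_\He|\Delta|\,dp\,\frac{dt}t\leq
C\sum_{i<j}\|\nabla f_i\|_2\|\nabla f_j\|_2\prod_{k\neq i,j}\|\nabla f_k\|_\infty\ ,\]
and we can define
\[I(f_0,\dots,f_q)=-\int_0^\infty\!\!\int_\He\Delta\,dp\,\frac{dt}t\ .\]

Let $f_i^\nu\to f_i$ in $\A_c(\He)$ for all $i$. The entries of the first two columns
converge in $L^2(dp\,dt/t)$, so a product of two of them converges in $L^1$. The
other entries are uniformly bounded and converge pointwise, by Lemma \ref{ext}.
Dominated convergence shows that $\Delta^\nu\to\Delta$ in $L^1$. Thus $I$ is
sequentially continuous.

Assume now that the $f_i$ are smooth, and put
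\[J(t)=\int_{\He\times\{t\}}F_0\,dF_1\wedge\dots\wedge dF_q\ .\]
Stokes' theorem gives $J(b)-J(a)=\int_a^b\int_\He\Delta\,dp\,dt/t$. As $t\to0$, the
number $J(t)$ tends to the integral \eqref{jac}. For $t\geq1$ the functions
$F_i$, $X_jF_i$ and $ZF_i$ are $O(t^{-q-1})$ and are supported in a set of volume
$O(t^{q+1})$, so $J(t)\to0$ as $t\to\infty$. Therefore $I$ is given by \eqref{jac} on
smooth functions. If the $f_i$ are Lipschitz, all first derivatives of
$\varphi_\epsilon*f_i$ are uniformly bounded and converge in $L^2$. Both $I$ and
\eqref{jac} pass to the limit, so they agree in this case too.

For general $U$, choose $\chi\in C_c^\infty(U)$ equal to one near the support of
$f_0$ and set
\[I_U(f_0,\dots,f_q)=I(f_0,\chi f_1,\dots,\chi f_q)\ .\]
For smooth functions this is \eqref{jac} and does not depend on $\chi$. To compare two
cutoffs in general, approximate $f_0$ by $\varphi_\epsilon*f_0$, and approximate the
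other $f_i$ by smooth functions near the supports of the cutoffs. The continuity of
$I$ shows that the two values agree. This gives the locality of $I_U$, and its
continuity is inherited from $I$. Uniqueness follows by approximation, using cutoffs
which exhaust $U$.

Finally, for smooth $f_i$ the functions $f_i\circ g$ are locally Lipschitz, and
\eqref{inv} is the change of variables formula for a bi-Lipschitz map with positive
Jacobian. The general case follows by approximation from
Proposition \ref{factor}(ii).
\end{proof}

\section{Godbillon-Vey cocycle}

Theorem \ref{integral} allows us to treat $f_0\,df_1\wedge\dots\wedge df_q$ as a
generalized form of top degree. In order to obtain a real cohomology class from it,
we place it in a resolution of the constant sheaf on which contact maps act.

Let $\Omega^k$ be the sheaf on $\He$ of Whitney's flat $k$-forms, that is, of locally
bounded measurable forms with locally bounded distributional differential. Thus
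$\Omega^0$ is the sheaf of locally Lipschitz functions. The complex $\Omega^\bullet$ is
a fine resolution of $\R$, and bi-Lipschitz homeomorphisms act on it by pull-back,
\cite{Wh}. In particular the compactly supported flat forms on an open ball have
cohomology only in degree $q$, where it is identified with $\R$ by integration. Define
\[\D^k(U)=\mathrm{Hom}_\R\big(\Omega_c^{q-k}(U),\R\big)\ ,\qquad
(dT)(\tau)=(-1)^{k+1}T(d\tau)\ ,\]
with no continuity imposed on the functionals. Partitions of unity show that $\D^k$
is a sheaf. On a ball the complex $\D^\bullet$ has cohomology only in degree zero,
generated by the integral. Hence
\[0\to\R\to\D^0\to\dots\to\D^q\to0\]
is exact. Contact maps preserve the orientation, so this is a sequence of
$\Gamma^\Lip$-equivariant sheaves, with the trivial action on $\R$. A smooth form
$\omega$ defines the functional $\tau\mapsto\int\omega\wedge\tau$, and this is a
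$\Gamma^\infty$-equivariant morphism from the de Rham resolution to $\D^\bullet$.

By Proposition \ref{factor}, $\A$ is also a $\Gamma^\Lip$-equivariant sheaf. By
Theorem \ref{integral} the formula
\[\mu(f_0\otimes\dots\otimes f_q)(\tau)=I_U(\tau f_0,f_1,\dots,f_q)\ ,
\qquad\tau\in\Omega^0_c(U)\ ,\]
defines an equivariant morphism of sheaves $\mu:\A^{\otimes(q+1)}\to\D^q$, the tensor
product being taken over $\R$.

Recall that a $\Gamma^\Lip$-structure on a CW complex $W$ is given by an open cover
$(U_i)$, continuous maps $p_i:U_i\to\He$, and continuous maps
$\gamma_{ij}:U_i\cap U_j\to\Gamma^\Lip$, such that $\gamma_{ij}(w)$ is a germ sending
$p_j(w)$ to $p_i(w)$ and $\gamma_{ij}\gamma_{jk}=\gamma_{ik}$. Two such cocycles define
the same structure if they are parts of a single one, \cite{Hae}. For an equivariant
sheaf $\mathcal S$ on $\He$, the inverse images $p_i^{-1}\mathcal S$ are glued by the
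$\gamma_{ij}$ to a sheaf $\mathcal S_W$ on $W$. This operation preserves stalks and is
therefore exact. So $\D^\bullet_W$ is a resolution of $\R$, and we have the iterated
connecting homomorphism
\[\partial:H^{q+1}(W;\D^q_W)\to H^{2q+1}(W;\R)\ .\]

By Proposition \ref{factor}(i), the germs of $\log\lambda_{\gamma_{ij}(w)}$ at $p_j(w)$
form a section $\ell_{ij}$ of $\A_W$ over $U_i\cap U_j$. The chain rule
$\lambda_{gh}=(\lambda_g\circ h)\lambda_h$ says that $\ell_{ij}+\ell_{jk}=\ell_{ik}$.
Thus the $\ell_{ij}$ define a class $[\ell]\in H^1(W;\A_W)$.

\begin{definition} The Godbillon-Vey class of the $\Gamma^\Lip$-structure is
\[\gv=\epsilon_n(n+1)^{q+1}\,\partial\mu_*\big([\ell]^{\cup(q+1)}\big)
\in H^{2q+1}(W;\R)\ ,\]
where the sign $\epsilon_n$ depends only on $n$ and is fixed in the Appendix.
\end{definition}

\begin{theorem}\label{class} This construction defines a class
$\gv\in H^{4n+3}(B\Gamma^\Lip;\R)$. For a smooth transversely contact foliation it
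is the classical Godbillon-Vey class.
\end{theorem}

\begin{proof} Neither the sheaves nor the class $[\ell]$ change when the cocycle is
enlarged, and every step commutes with pull-back by continuous maps. We obtain the
universal class by applying the construction to the universal structure on a CW model
of $B\Gamma^\Lip$. The second statement is a computation in the \v Cech-de Rham
complex, given in the Appendix.
\end{proof}

We use the same symbol for the pull-backs of $\gv$ to $B\Gamma^1$ and $B\Gamma^\infty$.

\section{Homotopy of the classifying space}

The derivative of an element of $\Gamma^1$ preserves $\ker\alpha$, its coorientation
and, up to a positive factor, its symplectic form. The group of linear maps with these
properties deformation retracts to $U(n)$. For $r=1$ and $r=\infty$ we thus have a map
$B\Gamma^r\to BU(n)$ classifying the normal bundle. Its homotopy fibre
$B\overline\Gamma{}^r$ is the framed classifying space for contact foliations of class
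$C^r$.

The example below is the restriction to the symplectic group of the classical
projective foliations associated with $SL(q+1,\R)$, \cite{KT}.

\begin{proposition}\label{example} The class $\gv$ is nonzero in
$H^{2q+1}(B\overline\Gamma{}^\infty;\R)$.
\end{proposition}

\begin{proof} Let $N=2n+2$ and let $S=Sp(N,\R)$, with Lie algebra $\mathfrak s$. This
group acts transitively on the sphere of rays in $\R^N$ and preserves its standard
cooriented contact structure. Choose a cocompact lattice $\Lambda\subset S$,
\cite{Bor}. The submersion $s\mapsto\R_+se_1$ defines a smooth transversely contact
foliation of the closed manifold $W=\Lambda\backslash S$. The derivative of $s$ at the
ray $\R_+e_1$ gives a $\Lambda$-invariant framing of the normal bundle, compatible
with the contact structure. Hence the classifying map of the foliation lifts to
$B\overline\Gamma{}^\infty$. By Theorem \ref{class} it is enough to show that its
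classical Godbillon-Vey class is nonzero.

Let $\theta=s^{-1}ds$. The foliation is defined by the form
$\omega=\theta_{21}\wedge\dots\wedge\theta_{N1}$. From
$d\theta=-\theta\wedge\theta$ and $\mathrm{tr}\,\theta=0$ we get
\[d\omega=\sum_{j=2}^N(\theta_{11}-\theta_{jj})\wedge\omega
=N\theta_{11}\wedge\omega\ .\]
So the Godbillon-Vey form is a nonzero multiple of the Lie algebra cocycle
\[\kappa=\theta_{11}\wedge(d\theta_{11})^q\in{\textstyle\bigwedge}^{2q+1}\mathfrak s^*\ .\]

Complexify $\kappa$ and restrict it to the compact real form $K=Sp(N,\C)\cap U(N)$.
The map $v:K\to S^{2N-1}=S^{2q+1}$, $v(k)=ke_1$, is a fibration. Its fibre is a compact
Lie group, whose homotopy groups in even degrees are finite. Consequently some map
$S^{2q+1}\to K$ has nonzero degree after composition with $v$. On $K$ we have
$\theta_{11}=\sum_j\bar v_j\,dv_j$, which is $\sqrt{-1}$ times the pull-back of the
standard contact form of the sphere. Thus $\kappa$ is a nonzero multiple of the
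pull-back of the volume form, and it is not exact on $K$. It follows that
$[\kappa]\neq0$ in $H^{2q+1}(\mathfrak s;\R)$.

Since $\mathfrak s$ is unimodular, its cohomology satisfies Poincar\'e duality,
\cite{Ko}. There is therefore a closed left invariant form $\kappa'$ such that
$\kappa\wedge\kappa'$ is a volume form on $W$. Hence $\kappa$ is not exact on $W$.
\end{proof}

\begin{theorem}\label{homotopy} For every $n\geq1$ the homomorphism
\[\gv:\pi_{4n+3}(B\overline\Gamma{}^1)\to\R\]
is nonzero, already on the image of $\pi_{4n+3}(B\overline\Gamma{}^\infty)$. In
particular $B\overline\Gamma{}^1$ is not contractible, and $B\Gamma^1\to BU(n)$ is not
a rational homology equivalence.
\end{theorem}

\begin{proof} The space $B\overline\Gamma{}^\infty$ is $q$-connected, \cite{McD},
\cite{Na}. For a $q$-connected space the rational Hurewicz homomorphism is surjective
in the positive degrees up to $2q+1$. By Proposition \ref{example} there is then an
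element $a\in\pi_{2q+1}(B\overline\Gamma{}^\infty)$ with $\gv(a)\neq0$. As $\gv$ is
pulled back from $B\overline\Gamma{}^1$, it has the same value on the image of $a$.
For the last statement, note that $\gv$ is a nonzero class of odd degree on
$B\Gamma^1$, while $BU(n)$ has no cohomology in odd degrees.
\end{proof}

\section{Group cocycles and the group $\Cont^1_c(M)$}

Let $M$ be a nonempty manifold of dimension $q$, without boundary, with a smooth
contact form $\alpha$. We denote by
\[\Cont^\infty_c(M)\subset\Cont^1_c(M)\subset\Cont_c^\Lip(M)\]
the groups of compactly supported transformations of $M$ which are, in Darboux charts,
contact maps of the indicated regularity. For a topological group $G$ we write
$G^\delta$ for the underlying discrete group and $B\overline G$ for the homotopy fibre
of $BG^\delta\to BG$.

The space $\A_c(M)$ is defined by means of Darboux charts. Applying a partition of
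unity to $f_0$ and using Theorem \ref{integral}, we obtain a multilinear form $I_M$ on
$\A_c(M)^{q+1}$ which is invariant under $\Cont_c^\Lip(M)$. For $g$ in this group,
define $u_g\in\A_c(M)$ by $g_*\alpha=e^{u_g}\alpha$, and put
\begin{equation}\label{bott}
c(g_0,\dots,g_{q+1})=I_M\big(u_{g_1}-u_{g_0},\ \dots,\ u_{g_{q+1}}-u_{g_q}\big)\ .
\end{equation}
Since $u_{gh}=u_g+u_h\circ g^{-1}$, the map $(g_0,g_1)\mapsto u_{g_1}-u_{g_0}$ is a
homogeneous 1-cocycle with values in $\A_c(M)$. Formula \eqref{bott} is its cup power
followed by an invariant linear form. Hence it defines a class
\[c\in H^{2n+2}\big(B\Cont_c^\Lip(M)^\delta;\R\big)\ .\]
By \eqref{gain} and Theorem \ref{integral}, the cocycle is continuous in the $C^1$
topology on contactomorphisms supported in a fixed compact set.

We use two facts about the smooth case. The first is Bott's formula, \cite{Bo}. Let $E$
be a smooth flat bundle over a closed oriented $(q+1)$-manifold $B$, with a closed
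oriented $q$-dimensional fibre and orientation preserving holonomy. Then, up to a
nonzero universal factor, the Godbillon-Vey number of $E$ is the value on $[B]$ of the
cocycle \eqref{bott}, with $I_M$ given by \eqref{jac} and with $u_g=\log(g_*m/m)$ for
any volume form $m$ on the fibre.

The second is the contact Mather-Thurston theorem of Nariman, \cite{Na}. The
tautological foliation of $B\overline{\Cont}{}^\infty_c(\He)\times\He$ is a framed
$\Gamma^\infty$-structure which is trivial near infinity in $\He$. The theorem states
that the adjoint of its classifying map,
\begin{equation}\label{MT}
B\overline{\Cont}{}^\infty_c(\He)\to\Omega^qB\overline\Gamma{}^\infty\ ,
\end{equation}
induces an isomorphism in homology. Here $\Omega^q$ denotes the iterated loop space.

\begin{lemma}\label{cycle} There are a closed oriented manifold $B$ of dimension $2n+2$
and a map $B\to B\overline{\Cont}{}^\infty_c(\He)$ such that $\langle c,[B]\rangle\neq0$.
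\end{lemma}

\begin{proof} Take $a\in\pi_{2q+1}(B\overline\Gamma{}^\infty)
=\pi_{q+1}(\Omega^qB\overline\Gamma{}^\infty)$ with $\gv(a)\neq0$. Its Hurewicz image in
$H_{q+1}(\Omega^qB\overline\Gamma{}^\infty)$ has a preimage under \eqref{MT}. By Thom's
theorem, \cite{Th}, this preimage multiplied by some integer $d\geq1$ is represented by
a map from a closed oriented manifold $B$. We get a foliation of $B\times\He$ which is
trivial outside $B\times D$, for a closed ball $D$.

The standard contact sphere $S^q$ minus a point is contactomorphic to $\He$. So the
foliation extends trivially to a flat bundle $E$ with total space $B\times S^q$. Its
classifying map to $B\Gamma^\infty$ agrees outside $B\times D$ with that of the trivial
foliation. The difference between the two images of $[B\times S^q]$ is the cycle
obtained by gluing the restrictions of the two maps to $B\times D$. By the definition
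of \eqref{MT}, it represents $\pm d$ times the Hurewicz image of $a$ in
$H_{2q+1}(B\Gamma^\infty)$. The classifying map of the trivial foliation factors through
$S^q$ and contributes zero. Hence the Godbillon-Vey number of $E$ is
$\pm d\,\gv(a)\neq0$.

Now apply Bott's formula, with a volume form equal to $\alpha\wedge(d\alpha)^n$ on $D$.
The resulting cocycle is $(n+1)^{q+1}c$.
\end{proof}

\begin{theorem}\label{group} Let $G=\Cont^1_c(M)$, with the $C^1$ topology. For every
$k\geq1$ the class $c^k$ is nonzero on the kernel of
\[H_{k(2n+2)}(BG^\delta;\Q)\to H_{k(2n+2)}(BG;\Q)\ .\]
In particular $BG^\delta\to BG$ is not a homology equivalence, and $c$ generates a
polynomial subalgebra in the real cohomology of each of the discrete groups
$\Cont^1_c(M)$ and $\Cont^\Lip_c(M)$.
\end{theorem}

\begin{proof} Take $B$ from Lemma \ref{cycle}; passing to a component, we may assume it
is connected. Choose $k$ disjoint charts in $M$, centred at $0\in\He$, in which the
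contact form is the standard one. Conjugation by a dilation $\delta_t$ moves the
foliated product over $B$ into any one of these charts. It does not change the cocycle
$c$, by \eqref{inv} and because $\delta_t$ has a constant conformal factor. The $k$
copies have disjoint supports and define a map $B^k\to B\overline G$. The image of
$[B^k]$ in the homology of $BG^\delta$ lies in the stated kernel.

If $g=g^1\cdots g^k$, with $g^i$ supported in the $i$:th chart, then
$u_g=\sum u_{g^i}$. The form $I_M$ vanishes when two of its smooth arguments have
disjoint supports. Hence the pull-back of $c$ to $B^k$ is the sum of the pull-backs of
$c|_B$ by the $k$ projections. Since $c|_B$ has even degree, equal to $\dim B$,
\[\langle c^k,[B^k]\rangle=k!\,\langle c,[B]\rangle^k\neq0\ .\]
The statement for $\Cont_c^\Lip(M)$ follows because $c$ is defined on that group.
\end{proof}

\begin{remark} \rm It is essential that the Lipschitz condition is the Euclidean one.
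The larger group of compactly supported homeomorphisms of $\He$ which are bi-Lipschitz
for the Carnot-Carath\'eodory metric is acyclic, by Mather's infinite repetition,
\cite{Ma}. Indeed, after a translation a finitely generated subgroup is supported in a
compact set $C$ not containing $0$. For small $t$ the sets $\delta_t^j(C)$, $j\geq0$,
are disjoint. Cutting off the contact Hamiltonian of the dilations, we obtain
$\rho\in\Cont_c^\infty(\He)$ equal to $\delta_t$ on a ball around $0$ containing $C$.
Dilations are similarities of the Carnot-Carath\'eodory metric, which is a length
metric. So $\sigma(g)=\prod_{j\geq1}\rho^jg\rho^{-j}$ has the same bi-Lipschitz constant
as $g$. The map $\sigma$ is a homomorphism on the subgroup, with
$g=\rho^{-1}\sigma(g)\rho\,\sigma(g)^{-1}$. Thus the group is binate, and binate groups
are acyclic, \cite{Be}. The argument is not available in $\Cont_c^\Lip(\He)$, since
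conjugation by $\delta_t$ multiplies the $z$-derivatives of the $x$ and $y$ components
of a map by $1/t$.
\end{remark}

\vskip 0.3in
\noindent \textsc{Appendix:} End of the proof of Theorem \ref{class}

\vskip 0.2in

\noindent The computation is the usual passage from the Godbillon-Vey form to its
\v Cech representative, compare \cite{Bo}. Let the structure be a smooth foliation of a
manifold $W$, so that the $p_i$ are smooth submersions. The sections $\ell_{ij}$ are now
smooth functions, constant on plaques, and
\[p_i^*\alpha=e^{\ell_{ij}}\,p_j^*\alpha\ .\]
The sheaves on $W$ induced by the smooth forms on $\He$ are the sheaves of basic forms.
They give a resolution of $\R$, which maps both to $\D_W^\bullet$ and to the de Rham
complex of $W$. On smooth functions $\mu$ is the ordinary product
$f_0\,df_1\wedge\dots\wedge df_q$. Therefore $\partial\mu_*([\ell]^{\cup(q+1)})$ is
represented in the \v Cech-de Rham complex of the cover, up to a sign depending only on
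$q$, by the cochain
\[\ell_{i_0i_1}\,d\ell_{i_1i_2}\wedge\dots\wedge d\ell_{i_qi_{q+1}}\ .\]
This complex is an associative differential graded algebra, with differential
$D=\check\delta+(-1)^pd$ in \v Cech degree $p$. Since $D\ell=-d\ell$, the cochain above
is $\ell(D\ell)^q$, again up to a sign depending only on $q$.

Choose smooth functions $u_i$ with $\ell_{ij}=u_j-u_i$. The forms
$e^{(n+1)u_i}p_i^*(\alpha\wedge(d\alpha)^n)$ agree on the overlaps and give a global
form $\omega$ defining the foliation. The restrictions of the $du_i$ to the leaves also
agree. We can thus choose a global 1-form $\eta$ such that
\[\beta_i=du_i-\eta\]
vanishes on the leaves. Then $d\omega=(n+1)\eta\wedge\omega$, and the classical
Godbillon-Vey class is $(n+1)^{q+1}[\eta\wedge(d\eta)^q]$.

Let $\mathcal J$ be the ideal of cochains whose values lie, locally, in the ideal
generated by the 1-forms vanishing on the leaves. It is stable under $D$, and
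$\mathcal J^{q+1}=0$. From $Du=\ell+\eta+\beta$ we get
\[\ell+\beta=-\eta+Du\ ,\qquad R:=-d\eta=D\ell+D\beta\ .\]
The cochains $\beta$, $D\ell$ and $R$ belong to $\mathcal J$. In particular
$\beta R^q=0$, and since $q$ is odd,
\begin{equation}\label{a1}
\ell R^q=(\ell+\beta)R^q=\eta\wedge(d\eta)^q+D(uR^q)\ .
\end{equation}
Next put
\[T=\sum_{k=0}^{q-1}(D\ell)^k\,\beta\,R^{q-1-k}\in\mathcal J^q\ .\]
The sum for $DT$ telescopes to $R^q-(D\ell)^q$. As $(D\ell)T=0$, we obtain
\begin{equation}\label{a2}
\ell R^q-\ell(D\ell)^q=\ell\,DT=-D(\ell T)\ .
\end{equation}
By \eqref{a1} and \eqref{a2}, the cocycles $\ell(D\ell)^q$ and $\eta\wedge(d\eta)^q$ are
cohomologous. Taking for $\epsilon_n$ the product of the two universal signs above, we
conclude that $\gv$ is the classical Godbillon-Vey class. \qed

\end{document}
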